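\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathfrak{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Hc}{\dot H^{-1/2,0}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global Solutions for the KP-I Equation in the Critical Sobolev Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish global well-posedness and scattering for the KP-I equation
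\[
u_t+u_{xxx}-3\partial_x^{-1}u_{yy}+6uu_x=0\qquad\text{in }\R^2
\]
for small data in the scale-invariant space $\Hc$. No spatial decay is assumed, and the flow is real analytic. We also show that every element of this space, of any size, is the scattering state of a global solution. Using the integrable structure of the equation, we bound interactions of every order and sum the entire normal form series. At the quadratic level there is a coercive combination of the phase and its gradient, resembling the one in the space-time resonance argument of Toprak and Xie.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study real solutions of the first Kadomtsev--Petviashvili equation (KP-I),
\begin{equation}\label{KP}
\begin{aligned}
&\partial_x\big(u_t+u_{xxx}+3(u^2)_x\big)=3u_{yy},\qquad (x,y)\in\R^2,\\
&u(0)=u_0 .
\end{aligned}
\end{equation}
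The equation was introduced in \cite{KP} to study the transverse stability of solitary waves. It describes long, nearly unidirectional waves in media with positive dispersion, such as shallow water with strong surface tension. Its free waves are $e^{it\omega(D)}u_0$, where
\[
\omega(\xi,\eta)=\xi^3+3\eta^2/\xi .
\]
Our subject is the small-data scattering problem for \eqref{KP} at critical regularity.

\subsection{Prior Work}
Equation \eqref{KP} is invariant under $u_\lambda=\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$. For the norms $\|u\|_{\dot H^{s,0}}=\||\xi|^s\hat u\|_{L^2}$ one has
\[
\|u_\lambda(0)\|_{\dot H^{s,0}}=\lambda^{s+\frac12}\|u(0)\|_{\dot H^{s,0}},
\]
so the critical space is $\Hc$.

For the KP-II equation, in which $u_{yy}$ has the opposite sign, the critical theory is known. After Bourgain's global result in $L^2$ \cite{Bo}, Hadac, Herr and Koch \cite{HHK} proved global well-posedness and scattering for small data in $\Hc$. Both works use the absence of nontrivial three-wave resonances.

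For KP-I these resonances fill a hypersurface. Molinet, Saut and Tzvetkov \cite{MST1} showed that the flow is not $C^2$ in any inhomogeneous space $H^{s_1,s_2}$; see also \cite{KT}. The equation has therefore mostly been treated as a quasilinear one. Global solutions were constructed in \cite{MST2,Ke}, and in the energy space by Ionescu, Kenig and Tataru \cite{IKT}. Local well-posedness holds in $H^{1,0}$ \cite{GPW} and in $H^{s,0}$ for $s>\frac12$ \cite{Guo}, one full derivative above scaling.

The scattering results that we know of require smooth and localized data. The closest to ours are those of Hayashi and Naumkin \cite{HN} and of Harrop-Griffiths, Ifrim and Tataru \cite{HIT}. Inverse scattering for localized data was developed in \cite{Ma,Zh} and applied to long-time asymptotics in \cite{MSaT,DLP}. Weighted spaces are also the usual setting for other quadratic dispersive equations in the plane; see \cite{GMS2,Liu}. To the best of our knowledge, neither well-posedness in $\Hc$ nor scattering in an unweighted Sobolev space was known for \eqref{KP}.

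\subsection{Method and main result}
The space-time resonance method of Germain, Masmoudi and Shatah \cite{GMS} applies when the phase $\varphi$ of an interaction and its frequency gradient do not vanish together. For a fourth-order Schr\"odinger equation, Toprak and Xie \cite{TX} implement it by finding a vector field $P$ for which
\[
Z=\varphi+P\cdot\nabla\varphi
\]
is coercive. Dividing by a regularized version of $Z$, they split the profile into an explicit quadratic term and a remainder, which are then estimated in weighted norms.

KP-I has an identity of the same kind, see \eqref{Z}. In the right coordinates the phase factors into two \emph{jumps}, and coercivity says that the jumps add up to the output frequency. Our proof uses no weights and rests on a normal form series that leaves no remainder. Since the equation is integrable, the term of order $n$ is explicit. Its divisor is a product of $n$ jumps, which again add up to the output frequency. Hence one jump is always large. We use it twice: we divide by it, and we exploit the transversality of the two waves that it separates. The other divisors may vanish, but their regularizations are uniformly bounded operators.

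A \emph{solution} is a real function in $L^2_{\rm loc}$ that satisfies \eqref{KP} in the sense of distributions. A solution $v$ on a time interval $I$ is \emph{regular} if $v,v_x\in C(I;L^2)\cap L^1_{\rm loc}(I;L^\infty)$. For example, solutions in $C(I;H^3)$ are regular. Let $X$ be the Banach space of all $u\in C(\R;\Hc)$ for which
\[
\|u\|_X=\sup_t\|u(t)\|_{\Hc}+\sup_Q\|u\|_{L^2(Q)}
\]
is finite, where $Q$ runs over the unit cubes of $\R^3$.

\begin{theorem}\label{th:main}
There are $\delta>0$ and a real analytic map $u_0\mapsto u$ from the ball $B_\delta=\{u_0\text{ real}:\|u_0\|_{\Hc}<\delta\}$ to $X$ with the following properties.
\begin{enumerate}[(i)]
\item $u$ is a global solution of \eqref{KP}, and $\|u\|_X\les\|u_0\|_{\Hc}$.
\item There are $u_\pm\in\Hc$ such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-e^{it\omega(D)}u_\pm\|_{\Hc}=0 .
\end{equation}
The maps $u_0\mapsto u_\pm$ are analytic diffeomorphisms onto neighborhoods of $0$.
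\item If $0\le s\le1$ and $u_0\in B_\delta\cap\dot H^{s,0}$, then $u\in C(\R;\dot H^{s,0})$ and $\|u(t)\|_{\dot H^{s,0}}\les\|u_0\|_{\dot H^{s,0}}$.
\item Any regular solution with datum $u_0\in B_\delta$ coincides with $u$, and $u$ is regular for a dense set of data. Thus the map is the unique continuous extension of the flow of regular solutions.
\end{enumerate}
\end{theorem}

For the final state problem no smallness is needed.

\begin{theorem}\label{th:wave}
For every real $u_+\in\Hc$ there are a global solution $u\in X$ and a function $u_-\in\Hc$ such that \eqref{scat} holds for both signs.
\end{theorem}

\begin{remark}
Both the smallness and the exponent in Theorem~\ref{th:main} are necessary. The lump $2\partial_x^2\log(1+(x-3t)^2+y^2)$ of \cite{MZ} is a traveling wave, so it does not scatter. It belongs to $\dot H^{s,0}$ for all $s>-1$. If moreover $s\ne-\frac12$, its rescalings have arbitrarily small norm in that space.

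The theorem is consistent with \cite{MST1}, because the counterexample there involves very low frequencies, which the norm of $\Hc$ penalizes. We do not claim uniqueness among all solutions in $X$.
\end{remark}

Several ingredients come from earlier work. The coordinates \eqref{kl} are classical, see \cite{Ma}. The series \eqref{series} is the Fredholm determinant form \cite{Po} of the dressing method of Zakharov and Shabat \cite{ZS}, and \eqref{ric} is a form of Sato's equations \cite{Sa}. The case $\gamma=1$ of Lemma~\ref{lem:lin} is the bilinear identity of Ozawa and Tsutsumi \cite{OT}. Our formula for $u_\pm$ is in the spirit of \cite{MSaT}. Critical results were derived from $L^2$ bounds on a scattering transform in \cite{Br,NRT}, for the Davey--Stewartson II equation. The main new step here is Lemma~\ref{lem:core}, together with the decomposition that leads to it.

\subsection{Organization of the paper}
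Section~\ref{sec:setup} introduces the normal form series and outlines the argument. Section~\ref{sec:alg} checks that the series yields solutions. Section~\ref{sec:disp} collects the linear estimates. The terms of the series are bounded in Section~\ref{sec:est}, and their long-time limits are studied in Section~\ref{sec:asy}. Section~\ref{sec:proof} completes the proofs of both theorems.

\subsection{Notations}
\begin{itemize}
\item $A\les B$ means $A\le CB$. Fourier transforms are unitary.
\item The letters $\lambda,\mu,\nu$ denote dyadic numbers from now on. $\Pi_\mu$ is the Littlewood--Paley projection in $x$, with symbol supported in $\mu/2\le|\xi|\le2\mu$. We also apply it to functions of one variable.
\item $\HS$ is the space of Hilbert--Schmidt operators on $L^2(\R,dk)$. We identify $F\in\HS$ with its kernel and write $\|F\|=\|F(k,l)\|_{L^2}$. The operator norm is $\|\cdot\|_{\rm op}$. We put $(f,g)=\int fg\,dk$.
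\item $\D\subset\HS$ consists of the kernels in $C_c^\infty(\R^2)$. These operators are trace class. If $A,B\in\D$ and $M$ is bounded, then $AMB\in\D$.
\item For $A\in\D$ we set $\check A(z,z')=\frac1{2\pi}\iint e^{i(kz-lz')}A(k,l)\,dk\,dl$. In the variable $z$, the operator $m(i\partial_k)$ is multiplication by $m(z)$. In particular
\begin{equation}\label{trace}
\tr\big(m(i\partial_k)A\big)=\int m(z)\check A(z,z)\,dz .
\end{equation}
\item $H=\one_{(0,\infty)}$ and $\sH=H(i\partial_k)$.
\item $\|v\|_{N_1}=\sup_t\|v(t)\|_{L^2(\R^2)}$ and $\|v\|_{N_2}=\sup_Q\|v\|_{L^2(Q)}$. Both norms are translation invariant.
\end{itemize}

\section{Set-up and Outline of the proof}\label{sec:setup}

We parametrize $\{\xi\ne0\}$ by $\{k\ne l\}$ through
\begin{equation}\label{kl}
\xi=k-l,\qquad \eta=k^2-l^2,\qquad \omega=4(k^3-l^3),\qquad d\xi\,d\eta=2|k-l|\,dk\,dl .
\end{equation}
Define $\cL:\HS\to\Hc$ by $\widehat{\cL F}(\xi,\eta)=-i\sgn(\xi)F(k,l)$. Then $\cL/\sqrt2$ is unitary, and $\cL F$ is real exactly when $F$ is self-adjoint. With
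\[
\theta(k)=kx+k^2y+4k^3t,\qquad \mathcal E\Phi=\frac1{2\pi}\iint e^{i\theta(k)-i\theta(l)}\Phi(k,l)\,dk\,dl,
\]
free waves take the form
\begin{equation}\label{free}
e^{it\omega(D)}\cL F=-2i\,\mathcal E\big((k-l)F\big).
\end{equation}

\subsection{Set-up for space-time resonance for bilinear terms}
Let two waves have parameters $(k_1,l_1)$ and $(k_2,l_2)$, and let $(\xi,\eta)$ be the sum of their frequencies. Their jumps are $j_1=k_1-l_2$ and $j_2=k_2-l_1$. The phase $\varphi=\omega(\xi_1,\eta_1)+\omega(\xi_2,\eta_2)-\omega(\xi,\eta)$ and its derivative at fixed $(\xi,\eta,\xi_1)$ are
\[
\varphi=-\frac{12\xi_1\xi_2}{\xi}\,j_1j_2,\qquad \partial_{\eta_1}\varphi=6(j_1-j_2).
\]
The choice $P=-\frac{\xi_1\xi_2}{2\xi}(j_1-j_2)$ gives
\begin{equation}\label{Z}
Z=\varphi+P\,\partial_{\eta_1}\varphi=-\frac{3\xi_1\xi_2}{\xi}(j_1+j_2)^2=-3\xi\xi_1\xi_2 .
\end{equation}
So there are no space-time resonances, and the reason is the relation $j_1+j_2=\xi$.

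\subsection{Set-up for space-time resonance for multilinear terms}
For a bounded function $m$ on $\R$ put
\[
\Op(m)=e^{-i\theta}m(i\partial_k)e^{i\theta}=m\big(i\partial_k-x-2ky-12k^2t\big).
\]
This operator depends on $(t,x,y)$, and $\|\Op(m)\|_{\rm op}\le\|m\|_{L^\infty}$. For $F_1,\dots,F_n\in\D$ define
\[
\tau_n=\tr\big(\Op(H)F_1\cdots\Op(H)F_n\big),\qquad u_n(F_1,\dots,F_n)=2\partial_x^2\tau_n .
\]
By \eqref{trace} and \eqref{free}, $u_1(F)=e^{it\omega(D)}\cL F$. Approximating $H(z)$ by $H(z)e^{-z/T}$ exhibits the divisors:
\[
\tau_n=\lim_{T\to\infty}\int_{\R^{2n}}\prod_{m=1}^n\frac{e^{i\theta(k_m)-i\theta(l_m)}F_m(k_m,l_m)}{2\pi\,(\frac1T-ij_m)}\,dk_m\,dl_m,\qquad j_m=k_m-l_{m-1},
\]
with indices taken modulo $n$. The output frequency is $\xi=\sum_m(k_m-l_m)$, so \eqref{Z} generalizes to
\begin{equation}\label{jumps}
j_1+\dots+j_n=\xi .
\end{equation}
For small self-adjoint $F$ our solution will be
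\begin{equation}\label{series}
u[F]=\sum_{n\ge1}\frac{(-1)^{n-1}}n\,u_n(F,\dots,F).
\end{equation}

\subsection{Decomposition of $\tau_n$}
Let $\chi\in C_c^\infty([-L,L])$ be real and even, with $\chi=1$ on $[-1,1]$. Except in Lemma~\ref{lem:large}, we fix one such function with $0\le\chi\le1$. We separate small and large jumps by writing
\[
H=H^\flat_\lambda+H^\sharp_\lambda,\qquad H^\flat_\lambda=\chi(D_z/\lambda)H .
\]
Given $n$ and $\mu$, let $\lambda$ be the largest dyadic number not exceeding $\mu/(4Ln)$. The ratio $\mu/\lambda$ does not depend on $\mu$ and is at most $8Ln$. We use \eqref{jumps} in the form
\begin{equation}\label{vanish}
\Pi_\mu\tr\big(\Op(H^\flat_\lambda)F_1\cdots\Op(H^\flat_\lambda)F_m\big)=0,\qquad 1\le m\le n .
\end{equation}
Indeed, $H^\flat_\lambda$ is entire with $|H^\flat_\lambda(z)|\les e^{L\lambda|\operatorname{Im}z|}$. So the trace is an entire function of $x$ of exponential type at most $nL\lambda\le\mu/4$, and it is bounded for real $x$. By the Paley--Wiener theorem its spectrum lies in $|\xi|\le\mu/4$.

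Now let $n\ge2$ and replace $H$ by $H^\flat_\lambda$ in $\tau_n$, one factor at a time. By \eqref{vanish} and the cyclicity of the trace,
\begin{equation}\label{decomp}
\Pi_\mu\tau_n=\sum_{m=1}^n\Pi_\mu\tr\big(\Op(H^\sharp_\lambda)\,F_mM_mF_{m-1}\big),\qquad M_m=O_{m+1}F_{m+1}\cdots F_{m-2}O_{m-1}.
\end{equation}
Here each $O_i$ is $\Op(H)$ or $\Op(H^\flat_\lambda)$, and $M_m=O_{m+1}$ if $n=2$.

In \eqref{decomp} we use only the operator norm of $M_m$. This leads to the estimate
\[
\|u_n(F_1,\dots,F_n)\|_X\le C^n\|F_1\|\cdots\|F_n\| .
\]
The inverse function theorem then represents every small datum as $u[F](0)$. The same estimate reduces scattering to the case of smooth kernels of rank one.

For large solutions we use the open set $\cO$ of self-adjoint $F\in\HS$ with spectrum in $(-1,\infty)$. It is the union, over $0<\epsilon<1<\rho$, of the open sets
\[
\cO_{\epsilon,\rho}=\{F\in\cO:\ \|F\|<\rho,\ \operatorname{spec}F\subset(-1+\epsilon,\infty)\}.
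\]

\section{The normal form series}\label{sec:alg}

Let $F\in\D$ and $G=e^{i\theta}Fe^{-i\theta}$. Then $\tau_n(F,\dots,F)=\tr(\sH G)^n$ is the integral of $\prod_m\check G(z_m,z_{m+1})$ over $(0,\infty)^n$. Changing $x$ translates all the variables $z_m$. Hence, for any polynomial $p$ with $p(0)=0$,
\begin{equation}\label{dx}
\partial_x\tr p(\sH G)=-\big(Gp'(\sH G)\big)^{\vee}(0,0).
\end{equation}
The series \eqref{series} corresponds to $p(\zeta)=\log(1+\zeta)$. The next lemma is classical, and we include a proof.

\begin{lemma}\label{lem:alg}
Let $F\in\D\cap\cO$, $R=G(1+\sH G)^{-1}$ and $w=\check R(0,0)$. Then $u=-2w_x$ is a smooth solution of KP-I, and $u,u_x$ are bounded on $\R^3$.
\end{lemma}

\begin{proof}
We have $R=G-G\sH(1+\sH G\sH)^{-1}\sH G$, and the inverse is uniformly bounded. So $R$ is self-adjoint, belongs to $\D$, and depends smoothly on $(t,x,y)$. Its kernel is uniformly bounded and has fixed compact support. Let $\Lambda$ be multiplication by $ik$. The functions $r_{ab}=(\Lambda^aR\Lambda^b)^\vee(0,0)$ are then smooth and bounded, and $w=r_{00}$ is real.

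Put $\partial_1=\partial_x$, $\partial_2=i\partial_y$ and $\partial_3=-\frac14\partial_t$, so that $\partial_jG=[\Lambda^j,G]$. Since $G(1-\sH R)=R=(1-R\sH)G$,
\[
\partial_jR=(1-R\sH)[\Lambda^j,G](1-\sH R)=[\Lambda^j,R]+(R\Lambda^j)\sH R-R\sH(\Lambda^jR).
\]
For $A,B\in\D$, integration by parts on $(0,\infty)$ gives
\[
\big((A\Lambda)\sH B-A\sH(\Lambda B)\big)^\vee(z,z')=\check A(z,0)\check B(0,z').
\]
Moving the factors $\Lambda$ across $\sH$ one at a time, we obtain
\begin{equation}\label{ric}
\partial_jr_{ab}=r_{a+j,b}-r_{a,b+j}+\sum_{c+d=j-1}r_{ac}r_{db}.
\end{equation}
Set $p=r_{10}+r_{01}$, $q=r_{10}-r_{01}$ and $s=r_{20}-2r_{11}+r_{02}$. From \eqref{ric},
\begin{align*}
&\partial_1w=q+w^2,\qquad \partial_1q=s+wq,\qquad \partial_1p=\partial_2w,\\
&\partial_1s=r_{30}-3r_{21}+3r_{12}-r_{03}+w(r_{20}+r_{02})-2r_{10}r_{01},\\
&\partial_2p=r_{30}+r_{21}-r_{12}-r_{03}+2wr_{11}+r_{10}^2+r_{01}^2,\\
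&\partial_3w=r_{30}-r_{03}+w(r_{20}+r_{02})+r_{10}r_{01}.
\end{align*}
The first two identities show that $u$ and $u_x$ are bounded, and that
\[
\partial_1^3w-6(\partial_1w)^2=\partial_1s+3ws-3q^2.
\]
By the last three, the right side equals $4\partial_3w-3\partial_2p$. Applying $\partial_1$ and using $\partial_1p=\partial_2w$, we get
\[
w_{xt}+w_{xxxx}-6(w_x^2)_x=3w_{yy}.
\]
Applying $-2\partial_x$ gives the equation for $u$.
\end{proof}

\section{Dispersion of the linear KP-I equation}\label{sec:disp}

\subsection{$L^2$ estimates}

\begin{lemma}\label{lem:lin}
Let $\Phi$ take values in a Hilbert space with norm $|\cdot|$. For $\gamma=1,2$,
\[
\big\|\,|\mathcal E\Phi|\,\big\|_{N_\gamma}^2\les\iint\frac{|\Phi(k,l)|^2}{|k-l|^\gamma}\,dk\,dl .
\]
\end{lemma}

\begin{proof}
For $\gamma=1$ this is Plancherel's theorem in $(x,y)$, by \eqref{kl}. For $\gamma=2$ we split $\Phi$ according to three regions. On $|k-l|\le1$ we use the case $\gamma=1$.

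On $|k-l|>1$, $|k+l|\ge\frac12|k-l|$, the map $(k,l)\mapsto(\xi,\omega)$ is injective for each sign of $k+l$. Its Jacobian is $12|k^2-l^2|\ge6|k-l|^2$. We apply Plancherel's theorem in $(x,t)$ for fixed $y$.

The remaining region is $|\xi|>1$, $|\eta|<\frac12\xi^2$, and there $\partial_\xi\omega\ge\frac94\xi^2$. So $(k,l)\mapsto(\eta,\omega)$ is injective for each sign of $\xi$, with Jacobian at least $|k-l|^3\ge|k-l|^2$. We apply Plancherel's theorem in $(y,t)$ for fixed $x$.
\end{proof}

\subsection{Limits along rays}
We write $\mathbf x=(x,y)$ and $\boldsymbol\xi=(\xi,\eta)$. The two lemmas below hold for either sign in $t\to\pm\infty$.

\begin{lemma}\label{lem:ray}
Let $\hat v_0\in C_c^\infty(\{\xi\ne0\})$ and $v=e^{it\omega(D)}v_0$. Let $h(t,\mathbf x)$ be bounded and continuous, and suppose $h(t,t\mathbf c)\to h_\infty(\mathbf c)$ for every $\mathbf c\in\R^2$. Then
\[
e^{-it\omega(D)}(hv)\to h_\infty(-\nabla\omega(D))v_0\qquad\text{in }L^2 .
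\]
\end{lemma}

\begin{proof}
We have $\det\nabla^2\omega=36$. Stationary phase gives $|v(t,t\mathbf c)|\les|t|^{-1}\langle\mathbf c\rangle^{-2}$ for $|t|\ge1$, and $\nabla\omega$ is a local diffeomorphism. Hence, for every $g$,
\[
\|g(\mathbf x/t)v(t)\|_{L^2}+\|g(-\nabla\omega)\hat v_0\|_{L^2}\les_{v_0}\|\langle\mathbf c\rangle^{-2}g\|_{L^2}.
\]
By dominated convergence we may replace $h$ by $h_\infty(\mathbf x/t)$, and by density we may take $h_\infty$ in the Schwartz class. Fourier inversion then reduces the claim to $h_\infty(\mathbf c)=e^{i\mathbf p\cdot\mathbf c}$. In that case the left side has Fourier transform
\[
e^{it(\omega(\boldsymbol\xi-\mathbf p/t)-\omega(\boldsymbol\xi))}\hat v_0(\boldsymbol\xi-\mathbf p/t),
\]
which tends to $e^{-i\mathbf p\cdot\nabla\omega}\hat v_0$ in $L^2$.
\end{proof}

\begin{lemma}\label{lem:op}
Let $m$ be bounded and measurable, with limits $0$ at $-\infty$ and $1$ at $+\infty$. Let $q_{\mathbf c}(\kappa)=c_1+2c_2\kappa+12\kappa^2$. Along the ray $\mathbf x=t\mathbf c$, as $t\to\pm\infty$, the operator $\Op(m)$ converges strongly to multiplication by the indicator of $\{\pm q_{\mathbf c}<0\}$.
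\end{lemma}

\begin{proof}
We have $\Op(m)=m(tA_t)$ with $A_t=t^{-1}i\partial_k-q_{\mathbf c}$. The space $C_c^\infty$ is a core for every $A_t$ and for $A=-q_{\mathbf c}$, and $A_tf\to Af$ on it. This implies strong resolvent convergence, so $g(A_t)\to g(A)$ strongly for every bounded continuous $g$ \cite[Theorems VIII.20 and VIII.25]{RS}.

The functions $a\mapsto m(ta)$ converge to $H(\pm a)$ uniformly outside any neighborhood of $0$. Let $\psi$ be a continuous cutoff to such a neighborhood. Then $(1-\psi)(A_t)m(tA_t)\to(1-\psi)(A)H(\pm A)$ strongly, and $\|\psi(A_t)f\|\to\|\psi(A)f\|$. The last quantity tends to zero as the neighborhood shrinks, because $A$ has trivial kernel.
\end{proof}

At the frequency with parameters $(k,l)$, the velocity $\mathbf c=-\nabla\omega$ equals $(12kl,-6(k+l))$. Then $q_{\mathbf c}(\kappa)=12(\kappa-k)(\kappa-l)$. Up to endpoints, the sets in Lemma~\ref{lem:op} are therefore
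\begin{equation}\label{J}
J_+=J_+(k,l)=\text{the interval between $k$ and $l$},\qquad J_-=\R\setminus J_+ .
\end{equation}

\section{Estimates on $\tau_n$}\label{sec:est}

\begin{lemma}\label{lem:core}
Let $A,B\in\D$. For each $\lambda$, let $M_\lambda(t,x,y)$ be strongly continuous with $\|M_\lambda\|_{\rm op}\le1$. Then, for $\gamma=1,2$,
\[
\sum_\lambda\lambda^{2+\gamma}\big\|\tr\big(\Op(H^\sharp_\lambda)AM_\lambda B\big)\big\|_{N_\gamma}^2\les_\chi\|A\|^2\|B\|^2 .
\]
\end{lemma}

\begin{proof}
The function $\Pi_\nu H$ is a fixed Schwartz function of $\nu z$. Hence $m_{\lambda,\nu}=\Pi_\nu H^\sharp_\lambda$ satisfies $\|m_{\lambda,\nu}\|_{L^1}\les_\chi\nu^{-1}$, and $H^\sharp_\lambda=\sum_{\nu\ge\lambda}m_{\lambda,\nu}$ in $L^1$.

Fix $\nu$ and let $I_p=[p\nu/8,(p+1)\nu/8)$ for $p\in\mathbb Z$. Introduce the $L^2(\R)$-valued waves
\[
a_p=\frac1{\sqrt{2\pi}}\int_{I_p}e^{i\theta(k)}A(k,\cdot)\,dk,\qquad b_q=\frac1{\sqrt{2\pi}}\int_{I_q}e^{-i\theta(l)}B(\cdot,l)\,dl ,
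\]
and denote their pointwise norms by $|a_p|$ and $|b_q|$. By \eqref{trace},
\[
\tr\big(\Op(m_{\lambda,\nu})AM_\lambda B\big)=\sum_{p,q}\int m_{\lambda,\nu}(z)\,\big(a_p(t,x+z,y),\,M_\lambda(t,x,y)\,b_q(t,x+z,y)\big)\,dz .
\]
The operator $M_\lambda$ does not depend on $z$, and $\int m_{\lambda,\nu}(z)e^{i(k-l)z}dz=0$ unless $\nu/2\le|k-l|\le2\nu$. So only the terms with $4\le|p-q|\le16$ contribute. By Minkowski's inequality,
\begin{equation}\label{point}
\big\|\tr\big(\Op(m_{\lambda,\nu})AM_\lambda B\big)\big\|_{N_\gamma}\les\nu^{-1}\|S_\nu\|_{N_\gamma},\qquad S_\nu=\sum_{4\le|p-q|\le16}|a_p||b_q| .
\end{equation}

We claim that, pointwise,
\begin{equation}\label{square}
S_\nu^2\les\sum_{|p-q|\ge4}|a_p|^2|b_q|^2 .
\end{equation}
Consider a term $|a_p||b_q||a_{p'}||b_{q'}|$ of $S_\nu^2$. If $|p-p'|\le20$, we bound it by $|a_p|^2|b_q|^2+|a_{p'}|^2|b_{q'}|^2$. If $|p-p'|>20$, we bound it by $|a_p|^2|b_{q'}|^2+|a_{p'}|^2|b_q|^2$, and then $|p-q'|>4$ and $|p'-q|>4$. In both cases each pair of indices is used a bounded number of times. This proves \eqref{square}.

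Now $|a_p||b_q|=|a_p\otimes b_q|$, and $a_p\otimes b_q=\mathcal E\Phi$ with $\Phi=\one_{I_p\times I_q}(k,l)\,A(k,\cdot)\otimes B(\cdot,l)$. Lemma~\ref{lem:lin} and \eqref{square} give
\[
c_\nu^2:=\nu^\gamma\|S_\nu\|_{N_\gamma}^2\les\iint_{|k-l|\ge\nu/4}\frac{\nu^\gamma}{|k-l|^\gamma}\,\|A(k,\cdot)\|_{L^2}^2\|B(\cdot,l)\|_{L^2}^2\,dk\,dl .
\]
Summing the geometric series under the integral, we get $\sum_\nu c_\nu^2\les\|A\|^2\|B\|^2$. Finally, \eqref{point} yields
\[
\lambda^{1+\frac\gamma2}\big\|\tr\big(\Op(H^\sharp_\lambda)AM_\lambda B\big)\big\|_{N_\gamma}\les\sum_{\nu\ge\lambda}(\lambda/\nu)^{1+\frac\gamma2}c_\nu ,
\]
and Young's inequality finishes the proof.
\end{proof}

For a bounded function $\tau$ on $\R^3$ we set
\[
[\tau]^2=\sum_\mu\big(\mu^3\|\Pi_\mu\tau\|_{N_1}^2+\mu^4\|\Pi_\mu\tau\|_{N_2}^2\big).
\]

\begin{lemma}\label{lem:X}
If $\tau$ is bounded, then $\|\partial_x^2\tau\|_X\les[\tau]$.
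\end{lemma}

\begin{proof}
Since $\tau$ is bounded, $\partial_x^2\tau=\sum_\mu\partial_x^2\Pi_\mu\tau$ in the sense of distributions. This gives the bound in $\Hc$, and also the bound in $N_2$ for the sum over $\mu<1$.

Let $\psi$ be a Schwartz function on $\R^3$ with $|\psi|\ge1$ on $Q$ and with spectrum in the ball of radius $\frac14$. For $\mu\ge1$ the functions $\psi\,\partial_x^2\Pi_\mu\tau$ have spectra of bounded overlap, and their $L^2(\R^3)$ norms are $\les\mu^2\|\Pi_\mu\tau\|_{N_2}$. Plancherel's theorem bounds their sum by $[\tau]$.
\end{proof}

\begin{corollary}\label{cor:multi}
For $n\ge2$ and $F_1,\dots,F_n\in\D$,
\begin{equation}\label{tau}
[\tau_n]\le C^n\|F_1\|\cdots\|F_n\| .
\end{equation}
For every $n\ge1$, $u_n$ extends to a multilinear map $\HS^n\to X$ of norm at most $C^n$.
\end{corollary}

\begin{proof}
In \eqref{decomp} we have $\|M_m\|_{\rm op}\le C^n\prod_{i\ne m,m-1}\|F_i\|$ and $\mu\les n\lambda$. So \eqref{tau} follows from Lemma~\ref{lem:core}. The bound on $u_n$ follows from Lemma~\ref{lem:X} if $n\ge2$, and from \eqref{free} and Lemma~\ref{lem:lin} if $n=1$.

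A translation in time by $t'$ amounts to replacing each $F_m$ by $e^{4it'k^3}F_me^{-4it'k^3}$. This is continuous in $t'$ with values in $\HS$, so $u_n\in C(\R;\Hc)$.
\end{proof}

To propagate regularity we use $\|F\|_{(s)}=\||k-l|^{s+1/2}F\|_{L^2}=2^{-1/2}\|\cL F\|_{\dot H^{s,0}}$.

\begin{lemma}\label{lem:tame}
Let $0\le s\le1$, and let $F_m\in\HS$ with $\|F_m\|_{(s)}<\infty$. Then $u_n\in C(\R;\dot H^{s,0})$ and
\[
\sup_t\|u_n(t)\|_{\dot H^{s,0}}\le C^n\sum_m\|F_m\|_{(s)}\prod_{i\ne m}\|F_i\| .
\]
\end{lemma}

\begin{proof}
We may assume $n\ge2$ and, by density, $F_m\in\D$. Given $\mu$, take $\lambda$ as in \eqref{vanish} and put $F_m^\flat=\chi((k-l)/\lambda)F_m$. The operator $e^{i\theta}F_m^\flat e^{-i\theta}$ has exponential type at most $L\lambda$ in $x$. As in \eqref{vanish}, it follows that $\Pi_\mu\tau_n(F_1^\flat,\dots,F_n^\flat)=0$. By multilinearity and \eqref{tau},
\[
\mu^{\frac32}\|\Pi_\mu\tau_n\|_{N_1}\le C^n\sum_m\|\one_{|k-l|\ge\mu/(8Ln)}F_m\|\prod_{i\ne m}\|F_i\| .
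\]
We multiply by $\mu^{s+1/2}$ and take the $\ell^2$ norm in $\mu$. Continuity in time follows as in Corollary~\ref{cor:multi}.
\end{proof}

For large $F$ we expand the logarithm around a different point. If $p(\zeta)=\sum_{m\ge1}c_m\zeta^m$ is a polynomial, we write $u_p[F]=\sum_mc_mu_m(F,\dots,F)$.

\begin{lemma}\label{lem:large}
The map $F\mapsto-2w_x$ of Lemma~\ref{lem:alg} extends to a continuous map $F\mapsto u[F]$ from $\cO$ to $X$, and every $u[F]$ is a solution. Near $0$ it is given by \eqref{series}. On $\cO_{\epsilon,\rho}$ it is the sum of the uniformly convergent series $\sum_{n\ge1}u_{p_n}[F]$, where
\[
p_n(0)=0,\qquad p_n'(\zeta)=\frac1{1+\rho}\Big(\frac{\rho-\zeta}{1+\rho}\Big)^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $F\in\D\cap\cO_{\epsilon,\rho}$. Constants may depend on $\epsilon$ and $\rho$. Let $\mathcal C$ be the circle $|\zeta-\rho|=\vartheta(1+\rho)$, where $\vartheta=1-\frac{\epsilon}{2(1+\rho)}$.

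If $0\le A\le1$, then $A^{1/2}FA^{1/2}$ is self-adjoint with spectrum in $[-1+\epsilon,\rho]$, and
\[
(\zeta-AF)^{-1}=\zeta^{-1}\big(1+A^{1/2}(\zeta-A^{1/2}FA^{1/2})^{-1}A^{1/2}F\big).
\]
So this resolvent is uniformly bounded on and outside $\mathcal C$. By a Neumann series, the same holds whenever $-\epsilon'\le A\le1+\epsilon'$, for some $\epsilon'=\epsilon'(\epsilon,\rho)>0$. Write $p_n'(\zeta)=p_n'(0)+\zeta q_n(\zeta)$. For such $A$, Cauchy's formula gives
\begin{equation}\label{qn}
|p_n'(0)|+\|q_n(AF)\|_{\rm op}\les\vartheta^n .
\end{equation}

We now choose $\chi$ so that $-\epsilon'\le H^\flat_\lambda\le1+\epsilon'$. Let $\chi_0$ be the cutoff used so far. Let $\phi\in C_c^\infty$ be even, with $\phi(0)=1$ and $\hat\phi\ge0$. Take
\[
\chi(\xi)=\phi(\xi/K)+\chi_0(\xi)\big(1-\phi(\xi/K)\big).
\]
The first term acts by convolution with a probability density, and the second tends to $0$ in $C_c^\infty$ as $K\to\infty$. So a large $K$ will do.

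Put $\tilde p_n(\zeta)=p_n(\zeta)-p_n'(0)\zeta$ and $A_\sigma=\Op(H^\flat_\lambda+\sigma H^\sharp_\lambda)$ for $0\le\sigma\le1$. Differentiating $\tr\tilde p_n(A_\sigma F)$ in $\sigma$ and using \eqref{vanish}, we get
\[
\Pi_\mu\tr\tilde p_n(\Op(H)F)=\Pi_\mu\tr\big(\Op(H^\sharp_\lambda)FM_\lambda F\big),\qquad M_\lambda=\int_0^1q_n(A_\sigma F)A_\sigma\,d\sigma .
\]
Lemmas~\ref{lem:core} and~\ref{lem:X}, together with \eqref{qn}, give $\|u_{p_n}[F]\|_X\les n^2\vartheta^n$. Each $u_{p_n}$ is continuous by Corollary~\ref{cor:multi}, so the bound holds on all of $\cO_{\epsilon,\rho}$ and the sum is continuous there.

We have $\sum_np_n'(\zeta)=(1+\zeta)^{-1}$ uniformly on $\mathcal C$. By \eqref{dx}, the sum therefore equals $-2w_x$ when $F\in\D$. For small $F$, the same reasoning applies to \eqref{series}. Finally, convergence in $X$ implies convergence in $L^2_{\rm loc}$, so limits of solutions are solutions.
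\end{proof}

\section{Asymptotics of $\tau_n$}\label{sec:asy}

With $J_\pm=J_\pm(k,l)$ as in \eqref{J}, define
\[
\Gamma_n^\pm(F_1,\dots,F_n)(k,l)=(F_1\one_{J_\pm}F_2\cdots\one_{J_\pm}F_n)(k,l).
\]
For $n\ge2$ this is bounded by $\|F_1(k,\cdot)\|_{L^2}\|F_2\|\cdots\|F_{n-1}\|\|F_n(\cdot,l)\|_{L^2}$. Hence $\|\Gamma_n^\pm\|\le\prod_m\|F_m\|$.

\begin{lemma}\label{lem:limit}
For $F_1,\dots,F_n\in\HS$ we have, in $\Hc$,
\[
\lim_{t\to\pm\infty}e^{-it\omega(D)}u_n(t)=\cL\sum_{m=1}^n\Gamma_n^\pm(F_m,F_{m+1},\dots,F_{m-1}).
\]
\end{lemma}

\begin{proof}
The case $n=1$ is trivial. By Corollary~\ref{cor:multi} and multilinearity, we may assume $F_m(k,l)=f_m(k)g_m(l)$ with $f_m,g_m\in C_c^\infty$. By \eqref{tau}, the contributions of very small and very large $\mu$ are small uniformly in $t$. So it is enough to prove convergence after applying a fixed $\Pi_\mu$.

The $m$-th trace in \eqref{decomp} now factors as $h_mv_m$, where
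\[
h_m=(g_m,M_mf_{m-1}),\qquad v_m=\mathcal E\Big(i\,\frac{1-\chi((k-l)/\lambda)}{k-l}\,f_m(k)g_{m-1}(l)\Big).
\]
The function $v_m$ is a free wave as in Lemma~\ref{lem:ray}. The function $h_m$ is bounded and continuous, and it converges along every ray by Lemma~\ref{lem:op}. By Lemma~\ref{lem:ray} and \eqref{J}, $h_mv_m$ is asymptotic in $L^2$ to the free wave
\[
\mathcal E\Big(i\,\frac{1-\chi((k-l)/\lambda)}{k-l}\,\Gamma_n^\pm(F_m,\dots,F_{m-1})\Big).
\]
On the support of the symbol of $\Pi_\mu$ we have $\chi(\xi/\lambda)=0$. We apply $2\partial_x^2\Pi_\mu$ and compare with \eqref{free}.
\end{proof}

For $F\in\cO$ and a measurable set $J$, put
\[
R_J=F(1+\one_JF)^{-1}=F-F\one_J(1+\one_JF\one_J)^{-1}\one_JF,\qquad \Gamma^\pm(F)(k,l)=R_{J_\pm(k,l)}(k,l).
\]
If $F\in\cO_{\epsilon,\rho}$, then for all $J$,
\begin{equation}\label{major}
|R_J(k,l)|\le W(k,l):=|F(k,l)|+\epsilon^{-1}\|F(k,\cdot)\|_{L^2}\|F(\cdot,l)\|_{L^2},\qquad\|W\|\le\rho+\rho^2/\epsilon .
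\end{equation}
The inverse $(1+\one_JF\one_J)^{-1}$ is analytic in $F$, uniformly in $J$. Hence $\Gamma^\pm$ are analytic maps from $\cO$ to the self-adjoint elements of $\HS$, and $\Gamma^\pm(F)=F+O(\|F\|^2)$.

\begin{corollary}\label{cor:scat}
For every $F\in\cO$, the solution $u[F]$ satisfies \eqref{scat} with $u_\pm=\cL\Gamma^\pm(F)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:limit}, $e^{-it\omega(D)}u_{p_n}[F]$ tends to the image under $\cL$ of the kernel $(Fp_n'(\one_{J_\pm}F))(k,l)$. We sum over $n$, using Lemma~\ref{lem:large} and \eqref{qn} with $A=\one_{J_\pm}$.
\end{proof}

\begin{lemma}\label{lem:onto}
Every self-adjoint $\Gamma_*\in\HS$ equals $\Gamma^+(F)$ for some $F\in\cO$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{planch}
\tfrac12\|\Gamma^+(F)\|^2=\tr\big(F-\log(1+F)\big),\qquad F\in\cO .
\end{equation}
Both sides are continuous, so we may take $F\in\D$. For $a<b$, differentiation in the endpoints gives
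\[
\partial_b\log\det(1+\one_{(a,b)}F)=R_{(a,b)}(b,b),\qquad \partial_aR_{(a,b)}(b,b)=|R_{(a,b)}(b,a)|^2 .
\]
Integrating the second identity in $a$, we find
\[
F(b,b)-R_{(-\infty,b)}(b,b)=\int_{-\infty}^b|\Gamma^+(F)(b,a)|^2\,da .
\]
Integrating in $b$ and using the first identity gives \eqref{planch}.

Next we show that the differential $d\Gamma^+(F)$ has a uniformly bounded inverse on each $\cO_{\epsilon,\rho}$. For self-adjoint $E\in\HS$, $k>l$ and $J=(l,k)$,
\[
(d\Gamma^+(F)E)(k,l)=\big((1-R_J\one_J)E(1-\one_JR_J)\big)(k,l).
\]
Let $\beta(k)=\int_{-\infty}^k\|W(k',\cdot)\|_{L^2}^2\,dk'$ and $e(k,l)=e^{-N|\beta(k)-\beta(l)|}$, and put $\tilde E=e|E|$. By \eqref{major}, the quantity $e\,|d\Gamma^+(F)E-E|$ at $(k,l)$ is at most
\begin{multline*}
\int_JW(k,k')e(k,k')\tilde E(k',l)\,dk'+\int_J\tilde E(k,l')e(l',l)W(l',l)\,dl'\\
+\iint_{J^2}W(k,k')\,e\big(k,\max(k',l')\big)\,\tilde E(k',l')\,e\big(\min(k',l'),l\big)\,W(l',l)\,dk'\,dl' .
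\end{multline*}
We apply the Cauchy--Schwarz inequality to each integral. The factors $W$ produce $\beta'(k)$ or $\beta'(l)$, since $W$ is symmetric. For every $a$ we have $\int\beta'(k)e(k,a)^2dk\le1/N$. So the three terms have $L^2$ norms at most $N^{-1/2}\|\tilde E\|$, $N^{-1/2}\|\tilde E\|$ and $N^{-1}\|\tilde E\|$ on $\{k>l\}$. The region $k<l$ follows by symmetry.

For a large absolute constant $N$, the operator $d\Gamma^+(F)-1$ thus has norm at most $\frac12$ with respect to the norm $\|eE\|$. Consequently $\|d\Gamma^+(F)^{-1}\|\le2e^{N\|W\|^2}$.

Finally, we solve $F'(\sigma)=d\Gamma^+(F(\sigma))^{-1}\Gamma_*$ with $F(0)=0$. Then $\Gamma^+(F(\sigma))=\sigma\Gamma_*$. For $\sigma\le1$, \eqref{planch} bounds $\sum_i(\zeta_i-\log(1+\zeta_i))$, where $\zeta_i$ are the eigenvalues of $F(\sigma)$. So the eigenvalues stay in a compact subset of $(-1,\infty)$, and $\sum_i\zeta_i^2$ stays bounded. Hence $F(\sigma)$ remains in a fixed $\cO_{\epsilon,\rho}$, whose closure lies in $\cO$, and $F'$ is bounded. The solution therefore extends to $\sigma=1$.
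\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Corollary~\ref{cor:multi}, the series \eqref{series} defines an analytic map from a ball of self-adjoint elements of $\HS$ to $X$. Its values are solutions, by Lemma~\ref{lem:large}. At time zero,
\[
u[F](0)=\cL F+\mathcal N(F),
\]
where $\mathcal N$ is analytic and vanishes to second order. By the inverse function theorem, every $u_0\in B_\delta$ equals $u[F](0)$ for a unique small self-adjoint $F$. This $F$ depends analytically on $u_0$, and $\|F\|\le\|u_0\|_{\Hc}$. Setting $u=u[F]$ proves (i). Part (ii) follows from Corollary~\ref{cor:scat} and $d\Gamma^\pm(0)=1$, after decreasing $\delta$.

For (iii), note that $F$ is the limit in $\HS$ of the iterates $F^{m+1}=\cL^{-1}(u_0-\mathcal N(F^m))$, $F^0=0$, and that $\|F^m\|\le\delta$. By Lemma~\ref{lem:tame},
\[
\|F^{m+1}\|_{(s)}\le\|u_0\|_{\dot H^{s,0}}+C\delta\|F^m\|_{(s)} .
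\]
If $C\delta\le\frac12$, Fatou's lemma gives $\|F\|_{(s)}\le2\|u_0\|_{\dot H^{s,0}}$. A second application of Lemma~\ref{lem:tame} proves (iii).

We turn to (iv). If $F\in\D$ is small and self-adjoint, then $u[F]$ is regular by Lemmas~\ref{lem:alg} and~\ref{lem:tame}. The corresponding data are dense in $B_\delta$.

Let $v$ be any regular solution. Taking Fourier transforms on $\{\xi\ne0\}$, we see that $e^{-it\omega(D)}v$ is locally absolutely continuous in $L^2$, with derivative $-6e^{-it\omega(D)}(vv_x)$. Hence, for two regular solutions $v$ and $\tilde v$,
\begin{equation}\label{diff}
\frac d{dt}\|v-\tilde v\|_{L^2}^2=-6\int v_x(v-\tilde v)^2\,dx\,dy .
\end{equation}
Suppose that $v(0)=u_0\in B_\delta$. Then $u_0\in L^2$, so $\|F\|_{(0)}<\infty$. Choose self-adjoint $F_m\in\D$ converging to $F$ in both $\|\cdot\|$ and $\|\cdot\|_{(0)}$. By Lemma~\ref{lem:tame}, $u[F_m]\to u$ in $L^\infty_tL^2$. By \eqref{diff} with $\tilde v=u[F_m]$ and Gronwall's inequality, $u[F_m](t)\to v(t)$ in $L^2$. Therefore $v=u$.
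\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wave}]
By Lemma~\ref{lem:onto} there is $F\in\cO$ with $\Gamma^+(F)=\cL^{-1}u_+$. By Lemma~\ref{lem:large}, $u[F]$ is a global solution in $X$. By Corollary~\ref{cor:scat}, it satisfies \eqref{scat} with the given $u_+$ and with $u_-=\cL\Gamma^-(F)$.
\end{proof}

\end{document}
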